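# Families of entire solutions to the complex Ginzburg–Landau system in three dimensions, and rigidity of their ends

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every entire solution of the complex Ginzburg–Landau system in $\mathbb R^3$ with energy $(4\pi+o(1))\,r\log r$ has a unique blow-down, which is a pair of perpendicular lines, and that there is a continuum of pairwise non-congruent such solutions. More generally, simple ends always converge to an equilibrium of point vortices on the sphere, and every finite reflection group with at least two mirrors carries a continuum of solutions with one end in each chamber. We also prove that the saddle solution of Caselli and Picenni is unique in its class and unstable.

## 1. Introduction

This work concerns entire solutions $u:\mathbb R^3\to\mathbb C$ of
$$-\Delta u=u(1-|u|^2)\tag{GL}$$
whose energy
$$E(u,B_r):=\int_{B_r}e(u),\qquad e(u):=\tfrac12|\nabla u|^2+\tfrac14(1-|u|^2)^2,$$
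grows like $r\log r$. A *blow-down* of $u$ is a subsequential limit, as $r\to\infty$, of the measures
$$\mu_r:=\frac{r^2e(u)(rx)}{\pi\log r}\,dx .$$

Caselli and Picenni [CP] constructed a saddle solution that vanishes on the cross $X:=\{x_1x_2=0,\ x_3=0\}$ and satisfies
$$\lim_{r\to\infty}\frac{E(u,B_r)}{r\log r}=4\pi .\tag{1.1}$$
They asked for a classification of the solutions with this growth. They also asked about other networks of lines, and about the uniqueness and stability of their solution.

Our main result says that the level (1.1) is rigid at infinity, and yet contains a continuum of solutions. Two solutions are *congruent* if they differ by an isometry of $\mathbb R^3$ and an orthogonal map of $\mathbb C$. A solution is *unstable* if the second variation of $E$ is negative on some compactly supported function.

**Theorem 1.1.**

1. *If an entire solution of* (GL) *satisfies* (1.1), *then there is a rotation $O$ such that $\mu_r\rightharpoonup\mathcal H^1\llcorner OX$ as $r\to\infty$.*
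2. *For every $c\in[0,1)$ there is an entire solution $u^c$ satisfying* (1.1) *with $u^c(0)=c$. These solutions are unstable and pairwise non-congruent.*

The first part assumes neither symmetry nor minimality. Both parts come from theorems that allow more ends.

Let $\ell(\tau)$ be the ray from the origin in the direction $\tau\in\mathbb S^2$. We say that $u$ has $N\ge1$ *simple ends* if $E(u,B_r)/(\pi r\log r)\to N$ and every blow-down is the length measure on $N$ distinct rays. For distinct points $\tau_i\in\mathbb S^2$ and integers $d_i$, the Kirchhoff energy is
$$\Psi(\tau):=-\sum_{i\ne k}d_id_k\log|\tau_i-\tau_k| .$$

**Theorem 1.2.** *A solution with $N$ simple ends has a unique blow-down $\sum_i\mathcal H^1\llcorner\ell(\tau_i)$. Its degrees $d_i$ around the outward oriented rays are $\pm1$ and add up to zero, and $(\tau_1,\dots,\tau_N)$ is a critical point of $\Psi$ on $(\mathbb S^2)^N$.*

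**Theorem 1.3.** *Let $G\subset O(3)$ be a finite reflection group with at least two mirrors, and let $\Delta\subset\mathbb S^2$ be an open chamber. For every $c\in[0,1)$ there is an entire solution $u^c$ with $|G|$ simple ends such that*
$$u^c(0)=c,\qquad u^c\circ g=u^c\ \ (g\in G),\qquad \mu_r\rightharpoonup\sum_{g\in G}\mathcal H^1\llcorner\ell(g\tau_G).$$
*Here $\tau_G$ is the unique point at which the conformal radius of $\Delta$ is maximal. These solutions are unstable and pairwise non-congruent.*

The mirrors $\{x_1=\pm x_2\}$ give Theorem 1.1(2). The three coordinate mirrors give the four diagonals of a cube, and the icosahedral group gives $120$ ends. In contrast with [CP], the symmetries do not force any zeros, and in general they do not determine the directions of the ends.

Finally, let $\mathcal R_k$ be the reflection $x_k\mapsto-x_k$, and let $Q:=\{x_1,x_2,x_3>0\}$.

**Theorem 1.4.** *The solution of* [CP] *is the only entire solution $u=u_1+iu_2$ with $E(u,B_r)=O(r\log r)$ and*
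$$u\circ\mathcal R_1=u\circ\mathcal R_2=-\bar u,\qquad u\circ\mathcal R_3=\bar u,\qquad u_1,u_2>0\ \text{ in }Q.\tag{1.2}$$
*It is unstable.*

### 1.1. A brief overview of related results

Under a logarithmic energy bound, solutions concentrate on stationary rectifiable varifolds [BBO, BOS]. Pigati and Stern [PS] proved that the density lies almost everywhere in $\{1\}\cup[2,\infty)$, and that all these values occur. Two lines crossing at any angle form a stationary varifold of density one, so Theorem 1.1(1) cannot be seen at this order. It is caused by the interaction between the ends, which is smaller than their energy by a factor $\log r$. This interaction is the spherical version of the renormalized energy of [BBH]. For nearly parallel filaments, its competition with length was studied in [CJ].

Entire minimizers are rigid. Following Sandier and Shafrir [SS], Liu and Zhao [LZ1] proved that nonconstant minimizers with natural energy growth are straight vortices up to dimension four. They also classified the stable planar solutions with $|u|\to1$ [LZ2]. The closest constructions of non-minimizing solutions in $\mathbb R^3$ are the helical filaments of [DPMR] and the saddle of [CP].

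For the Allen–Cahn equation in the plane, the saddle solution belongs to a family of four-ended solutions along which the angle between the ends varies [DKPW, KLP]. Theorem 1.1 shows that in codimension two a parameter survives, although the angle is always a right angle.

Our classification at the level (1.1) concerns blow-downs, and we do not list all the solutions. In particular, we do not know whether $c$ determines $u^c$. We also leave open the exact Morse index and the case of ends with higher multiplicity.

### 1.2. Structure of the proof

In Section 3 we solve (GL) in $B_R$, treating the positions of the boundary vortices as unknowns. A fixed point argument chooses them so that $u(0)=c$. These solutions are not obtained by minimization, so the comparison argument of [CP] is not available to bound their energy at smaller scales.

We replace it by a law of motion for the ends, proved in Sections 4 and 5. Let $s\to\infty$ and look at the scale $r=e^{\sigma s}$. One sees rays with directions $\tau_i$, weights $\theta_i$ and degrees $d_i$, and on a dense open set of values of $\sigma$ they satisfy
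$$\frac{d}{d\sigma}\big(\sigma\theta_i\tau_i\big)=d_i^2\,\tau_i+\nabla_i\Psi(\tau).\tag{1.3}$$
Thus simple ends follow the ascending gradient flow of $\Psi$, with $\log\log r$ as time. Equation (1.3) is a balance of forces, in the spirit of the Hamiltonian identities of [Gui].

In Section 6 we make (1.3) quantitative and prove the rigidity statements. In Section 7 we use it to let $R\to\infty$. Section 8 treats the saddle solution. The results that we quote from [BBO, BOS, PS] are stated in the appendix.

## 2. Preliminaries and notation

All our solutions satisfy $|u|\le1$. For entire solutions this follows from the Keller–Osserman estimate for $(|u|^2-1)^+$. Hence $|\nabla u|\le C$ at distance at least one from the boundary of the domain.

The rescaling $v=u_r:=u(r\,\cdot)$ solves
$$-\Delta v=\varepsilon^{-2}v(1-|v|^2),\qquad\varepsilon=1/r.\tag{GL$_\varepsilon$}$$
For such a map we write
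$$W_\varepsilon:=\frac{(1-|v|^2)^2}{4\varepsilon^2},\qquad e_\varepsilon:=\tfrac12|\nabla v|^2+W_\varepsilon,\qquad E_\varepsilon:=\int e_\varepsilon,$$
$$j(v):=\operatorname{Im}(\bar v\nabla v),\qquad S_{ab}:=e_\varepsilon\delta_{ab}-\partial_av\cdot\partial_bv,\qquad K(v):=\overline{\{|v|<1/2\}} .$$
The current $j$ and the stress tensor $S$ are divergence free. For a vector field $j$ we set $S[j]:=\frac12|j|^2I-j\otimes j$. We write $\nu:=x/|x|$, and we extend functions on $\mathbb S^2$ to be homogeneous of degree zero.

Testing $\operatorname{div}S=0$ with $x$ gives
$$E(u,B_r)+2\int_{B_r}W_1=r\int_{\partial B_r}\big(e(u)-|\partial_\nu u|^2\big).\tag{2.1}$$
Thus $F(s):=e^{-s}E(u,B_{e^s})$ satisfies the monotonicity formula
$$F'(s)=\int_{\partial B_r}|\partial_\nu u|^2+\frac2r\int_{B_r}W_1,\qquad r=e^s.\tag{2.2}$$

Fix a nonnegative $\zeta\in C_c^\infty((1,2))$ with integral one. For a smooth map $Y:\mathbb S^2\to\mathbb R^3$, define the averaged flux
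$$P^Y(s):=\int\zeta(|x|)\,Y\cdot S\nu\,dx,$$
where $S$ is the stress tensor of $u_r$ and $r=e^s$. The flux through a sphere is invariant under rescaling, so the divergence theorem gives
$$\frac{d}{ds}P^Y=\int\zeta(|x|)\,|x|\;S:\nabla Y\,dx .\tag{2.3}$$
By (2.2) and the Cauchy–Schwarz inequality,
$$\Big|P^Y(s)-\int\zeta\,e_\varepsilon\,Y\cdot\nu\Big|\le C\|Y\|_\infty\,F(s+1)^{1/2}\big(F(s+1)-F(s)\big)^{1/2}.\tag{2.4}$$

Given distinct $\tau_i\in\mathbb S^2$ and integers $d_i$ with $\sum d_i=0$, let
$$h_\tau:=\sum_id_i\log|\nu-\tau_i|,\qquad j_\tau:=\nu\times\nabla h_\tau .$$
Then $\operatorname{div}j_\tau=0$ and $\operatorname{curl}j_\tau=2\pi\sum_id_i\tau_i\,\mathcal H^1\llcorner\ell(\tau_i)$.

**Lemma 2.1.** *If $\chi\in C^\infty(\mathbb S^2)$ equals one near $\tau_i$ and zero near the other points $\tau_k$, then*
$$\int\zeta(|x|)\,|x|\,S[j_\tau]\nabla\chi\,dx=\pi\big(d_i^2\tau_i+\nabla_i\Psi(\tau)\big).$$

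*Proof.* By homogeneity the integral equals $\int_{\mathbb S^2}S[j_\tau]\nabla\chi$. For a constant vector $a$, the field $S[j_\tau]a$ is homogeneous of degree $-2$ and divergence free off the rays. Its tangential part is therefore divergence free on the punctured sphere. Hence the integral equals
$$-\oint S[j_\tau]n=-\oint\big(\partial_nh_\tau\nabla h_\tau-\tfrac12|\nabla h_\tau|^2n\big),$$
taken over the circle of small geodesic radius $\rho$ around $\tau_i$, with conormal $n$ pointing away from $\tau_i$.

On this circle $\nabla h_\tau=d_in/\rho+g+O(\rho)$, where $g:=\sum_{k\ne i}d_k\nabla_i\log|\tau_i-\tau_k|$. The last integrand is then $d_i^2n/(2\rho^2)+d_ig/\rho+O(1)$. Since $\oint n=-2\pi\sin^2\!\rho\;\tau_i$, letting $\rho\to0$ gives $\pi d_i^2\tau_i-2\pi d_ig$. ∎

## 3. Solutions in $B_R$ with prescribed value at the origin

Let $G$ and $\Delta$ be as in Theorem 1.3, and put $N:=|G|$. We call $G$ *dihedral* if all its mirrors contain a common line, which we then take to be the $x_3$-axis. In this case $\Delta$ is a lune; otherwise it is a triangle.

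**Definition 3.1.** A map $u$ is *symmetric* if $u\circ g=u$ for all $g\in G$ and, when $G$ is dihedral, also $u\circ\mathcal R_3=\bar u$.

**Proposition 3.2.** *For every $c\in[0,1)$ and $R\ge2$ there is a symmetric solution of* (GL) *in $B_R$ with*
$$|u|\le1,\qquad u(0)=c,\qquad E(u,B_R)\le N\pi R\log R+CR,$$
*where $C$ depends only on $G$.*

*Proof.* **Step 1. The boundary data.** Let $Z$ be a conformal map from $\Delta$ onto the unit disk $D$. It extends continuously to the closures. If $G$ is dihedral, we choose it so that $Z\circ\mathcal R_3=\bar Z$ and set $\mathcal P:=[-1,1]$. Otherwise we set $\mathcal P:=\overline D$.

For $p\in\mathcal P$ with $|p|<1$ and $\omega\in\overline\Delta$, define
$$g_p(R\omega):=\frac{Z_p(\omega)}{\max\{|Z_p(\omega)|,1/R\}},\qquad Z_p:=\frac{p-Z}{1-\bar pZ},$$
and extend $g_p$ to $\partial B_R$ by $G$-invariance. For $|p|=1$ let $g_p\equiv p$. Each $g_p$ is symmetric and belongs to $H^1(\partial B_R)$. By dominated convergence, $p\mapsto g_p$ is continuous from $\mathcal P$ to $L^2(\partial B_R)$.

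Let $|p|<1$. By conformal invariance, the Dirichlet energy of $g_p$ in one chamber is $\pi\log R+\pi$. Since $\Delta$ lies in a hemisphere, stereographic projection turns $Z_p^{-1}$ into a holomorphic self-map of $D$. Its derivative is uniformly bounded on $\{|z|\le1/2\}$, so $\{|Z_p|<1/R\}$ has area at most $CR^{-2}$. Therefore
$$\int_{\partial B_R}\tfrac12|\nabla^\top g_p|^2+W_1(g_p)\le N\pi\log R+C .\tag{3.1}$$

A bounded solution with datum $g_p$ is the harmonic extension of $g_p$ plus a function in $C^1(\overline{B_R})$ that vanishes on the boundary. Dropping the radial term in (2.1) and letting $r\uparrow R$, we obtain
$$E(u,B_R)\le R\int_{\partial B_R}\tfrac12|\nabla^\top g_p|^2+W_1(g_p).\tag{3.2}$$
In particular, $u\equiv p$ if $|p|=1$.

**Step 2. The fixed point.** Let $\mathcal C\subset L^2(B_R;\mathbb C)$ be the closed convex set of symmetric maps with $|u|\le1$. For $(u,p)\in\mathcal C\times\mathcal P$, solve
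$$-\Delta v+2v=u(3-|u|^2)\ \text{ in }B_R,\qquad v=g_p\ \text{ on }\partial B_R .$$
The right-hand side has modulus at most $2$, so $v\in\mathcal C$ by the maximum principle and uniqueness. In the dihedral case $v(0)$ is real.

Let $\Pi$ be the nearest point projection onto $\mathcal P$. By interior estimates and the bound $|v|\le1$, the map
$$(u,p)\longmapsto\big(v,\ \Pi(p+c-v(0))\big)$$
is continuous and has relatively compact image. By Schauder's theorem it has a fixed point $(u,p)$, and $u$ solves (GL).

If $|p|=1$, then $u\equiv p$ and hence $p=\Pi(c)=c$, which is impossible. So $|p|<1$, and this forces $u(0)=c$. The energy bound follows from (3.1) and (3.2). ∎

## 4. Estimates for the current

The estimates of this section follow known lines. The splitting of the current comes from [BBO], and a bound like Corollary 4.2 appears for minimizers in [LZ1, Lemma 2.6].

For a solution $v$ of (GL$_\varepsilon$), put $q:=j/\max\{|v|^2,1/4\}$. Outside $K(v)$ this is the gradient of the phase. Since $|\nabla v|\le C/\varepsilon$,
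$$|\operatorname{curl}q|\le CW_\varepsilon,\qquad|j-q|\le C\varepsilon\,W_\varepsilon^{1/2}|\nabla v|\le CW_\varepsilon^{1/2}.\tag{4.1}$$

**Lemma 4.1.** *Let $v$ solve* (GL$_\varepsilon$) *in $B_4$, with $E_\varepsilon(v,B_4)\le\Lambda|\log\varepsilon|$ and $\varepsilon$ small. Then $j=h+\tilde\jmath$ in $B_2$, where $h$ is harmonic and $\|\tilde\jmath\|_{L^{5/4}(B_2)}\le C(\Lambda)$. Moreover,*
$$E_\varepsilon(v,B_1)\le C(\Lambda)\Big(|\log\varepsilon|\int_{B_3}W_\varepsilon+\|j\|^2_{L^1(B_2)}+|\log\varepsilon|^{1/2}\Big).\tag{4.2}$$

*Proof.* Take $\xi\in C_c^\infty(B_3)$ equal to one on $B_2$, and set
$$\tilde\jmath:=(-\Delta)^{-1}\operatorname{curl}(\xi\operatorname{curl}q)+(-\Delta)^{-1}\operatorname{curl}\operatorname{curl}\big(\xi(j-q)\big).$$
Since $\operatorname{div}j=0$, the field $h:=j-\tilde\jmath$ is harmonic in $B_2$. The first operator has a kernel bounded by $C|x|^{-2}$, and the second is bounded on $L^2$. The $L^{5/4}$ estimate thus follows from (4.1) and Theorem A.1.

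Integrating the monotonicity formula centered at $x\in B_3$ gives
$$\int_{B_3}\frac{W_\varepsilon(y)}{|x-y|}\,dy\le C|\log\varepsilon| .$$
Consequently
$$\|\tilde\jmath\|_{L^2}^2\le C\iint_{B_3\times B_3}\frac{W_\varepsilon(x)W_\varepsilon(y)}{|x-y|}+C\int_{B_3}W_\varepsilon\le C|\log\varepsilon|\int_{B_3}W_\varepsilon .$$
Also $\sup_{B_1}|h|\le C(1+\|j\|_{L^1(B_2)})$. This bounds $\int_{B_1}|j|^2$ by the right-hand side of (4.2).

With $w:=1-|v|^2$ we have
$$|\nabla v|^2=|j|^2+\tfrac14|\nabla w|^2+w|\nabla v|^2,\qquad\int_{B_2}w|\nabla v|^2\le C\int_{B_2}W_\varepsilon^{1/2}|\nabla v|\le C|\log\varepsilon|^{1/2}.$$
Testing $-\Delta w+2\varepsilon^{-2}|v|^2w=2|\nabla v|^2$ with $w$ times a squared cutoff gives the same bound for $\int_{B_1}|\nabla w|^2$. ∎

**Corollary 4.2.** *Let $u$ solve* (GL) *in $B_R$, with $E(u,B_\rho)\le\Lambda\rho\log\rho$ for $r\le\rho\le R$, where $r\ge r_0(\Lambda)$. Then, for $r\le\rho\le R/\log R$,*
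$$\|j(u)\|_{L^{5/4}(B_\rho)}\le C(\Lambda)\rho^{7/5},\qquad\|j(u)\|_{L^1(B_\rho)}\le C(\Lambda)\rho^2 .$$

*Proof.* The quantity $A(\rho):=\rho^{-7/5}\|j\|_{L^{5/4}(B_\rho)}$ is invariant under rescaling. Lemma 4.1 and the interior estimate for $h$ give
$$A(\lambda\rho)\le C\lambda A(\rho)+C(\Lambda,\lambda)\qquad\text{for }\lambda\le1/4 .$$
Fix $\lambda$ with $C\lambda\le\lambda^{1/2}$ and iterate, starting from $A(R)\le C\sqrt{\log R}$. We get $A(\rho)\le C+C(\rho R^{-1}\log R)^{1/2}$. The second bound follows from Hölder's inequality. ∎

**Lemma 4.3.** *Let $v$ solve* (GL$_\varepsilon$) *with $|v|\ge1/2$ in a ball $B_{4\eta}$, where $\eta\ge\varepsilon$. Then*
$$\int_{B_\eta}e_\varepsilon\le C\eta^{-3}\|j\|_{L^1(B_{4\eta})}^2+C\int_{B_{4\eta}}W_\varepsilon .\tag{4.3}$$
*If $\int_{B_{4\eta}}(|j|+W_\varepsilon)\le M$, then there is a harmonic function $h$ such that*
$$\|j-\nabla h\|_{L^2(B_\eta)}+\|S-S[j]\|_{L^1(B_\eta)}\le C(\eta,M)\,\varepsilon^\gamma,\tag{4.4}$$
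*where $\gamma>0$ is universal.*

*Proof.* Write $v=\rho e^{i\varphi}$, so that
$$\operatorname{div}(\rho^2\nabla\varphi)=0,\qquad-\Delta(1-\rho)+\varepsilon^{-2}\rho(1+\rho)(1-\rho)=\rho|\nabla\varphi|^2 .$$
The first equation is uniformly elliptic. By local boundedness and Meyers' estimate [Me], for some universal $p>2$ the $L^p$ mean of $\nabla\varphi$ on $B_{2\eta}$ is controlled by its $L^1$ mean on $B_{4\eta}$. The second equation gives
$$\int_{B_\eta}|\nabla\rho|^2+W_\varepsilon\le C\int_{B_{2\eta}}(1-\rho)|\nabla\varphi|^2+\eta^{-2}(1-\rho)^2 .$$
This proves (4.3).

Since $\int(1-\rho)^2\le4M\varepsilon^2$, Hölder's inequality shows that the last right-hand side is bounded by $C(\eta,M)$ times a positive power of $\varepsilon$. Now
$$|S-S[j]|\le C\big(|\nabla\rho|^2+W_\varepsilon+(1-\rho)|\nabla\varphi|^2\big),\qquad\Delta\varphi=\operatorname{div}\big((1-\rho^2)\nabla\varphi\big).$$
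So (4.4) holds, with $h$ the harmonic replacement of $\varphi$ in $B_\eta$. ∎

## 5. The motion of the ends

In this section $0<a<b$ and $s_n\to\infty$. The maps $u_n$ solve (GL) in balls of radius at least $e^{bs_n}$, and
$$C^{-1}s_n\le F_n(as_n)\le F_n(bs_n)\le Cs_n .\tag{5.1}$$
Along a subsequence, $F_n(\sigma s_n)/(\pi s_n)$ converges on $(a,b)$ to a positive nondecreasing function $f(\sigma)$. Let $I$ be its set of continuity points.

A *limit at $\sigma$* is obtained from a subsequence and radii $r_n$ with $\log r_n/s_n\to\sigma$. It consists of the limit $\mu$ of the normalized energy measures of $v_n:=(u_n)_{r_n}$ and the weak $L^{5/4}_{\rm loc}$ limit $j$ of their currents. Such limits exist by Corollary 4.2.

**Lemma 5.1.** *Every limit at $\sigma\in I$ has the form $\mu=\sum_i\theta_i\mathcal H^1\llcorner\ell(\tau_i)$, $j=j_\tau$, where*
$$\theta_i\in\{1\}\cup[2,\infty),\qquad\sum\theta_i=f(\sigma)/\sigma,\qquad\sum\theta_i\tau_i=0,\qquad\sum d_i=0 .$$
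*The sets $K(v_n)$ converge locally to the union of the rays, and off the rays the stress tensors converge to $S[j_\tau]$ in $L^1_{\rm loc}$. For large $n$, $d_i$ is the degree of $v_n$ on a fixed small circle around $\ell(\tau_i)$.*

*Proof.* Let $V$ be the varifold of Theorem A.3. Off its support, Lemma 4.3 shows that the energies are locally bounded, that the currents converge in $L^2_{\rm loc}$, and that the stress tensors converge to $S[j]$. In particular $\mu=|V|$.

Since $\sigma\in I$, we have $\mu(B_L)=Lf(\sigma)/\sigma$ for every $L$. Equality in the monotonicity formula for varifolds makes $V$ a cone. The statements about $\theta_i$ follow from Theorem A.3 and stationarity.

By (4.1) and Theorem A.1, $\operatorname{curl}j$ is a divergence free measure supported on the rays. It therefore equals $2\pi\sum d_i\tau_i\mathcal H^1\llcorner\ell(\tau_i)$, with constants $d_i$ that add up to zero. These are the degrees, because the phase gradients converge in $L^2_{\rm loc}$ off the rays. Finally, $j-j_\tau$ is harmonic in $\mathbb R^3$, and $\int_{B_L}|j-j_\tau|\le CL^2$ by Corollary 4.2. Hence it vanishes. ∎

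The next lemma shows that the rays cannot move much over $\delta s_n$ dyadic scales.

**Lemma 5.2.** *Fix a limit at $\sigma_0\in I$, with directions $\tau_i$, and a small $\eta>0$. There is $\delta>0$ such that, for large $n$ in the corresponding subsequence,*
$$x\in K(u_n),\quad\big|\log|x|-\sigma_0s_n\big|\le\delta s_n\quad\Longrightarrow\quad\min_i\big|x/|x|-\tau_i\big|<\eta/2 .$$

*Proof.* Put $t_n:=\log r_n$. Suppose that the statement fails. Let $t_n^*$ be the closest value to $t_n$ for which the conclusion fails at some point $x_n\in K(u_n)$ with $\log|x_n|=t_n^*$. Along a subsequence $t_n^*-t_n=o(s_n)$, while $|t_n^*-t_n|\to\infty$ by Lemma 5.1. Let $t_n'$ lie between $t_n$ and $t_n^*$, at distance $3$ from $t_n^*$.

Take cutoffs $\chi_i$ on $\mathbb S^2$ with disjoint supports, equal to one within distance $\eta$ of $\tau_i$, and let
$$Y:=\sum_i\chi_i\,(\nu-\tau_i).$$
Where $\chi_i=1$ we have $|x|\,S:\nabla Y=2W_\varepsilon+|\partial_\nu v|^2$. For $s$ between $t_n$ and $t_n'$, the rest of the annulus $\{1\le|x|\le2\}$ stays at a fixed distance from the rescaled set $K$. Thus (2.3), Corollary 4.2, (4.3) and Theorem A.1 give
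$$\Big|\frac{d}{ds}P_n^Y\Big|\le C+C\big(F_n(s+1)-F_n(s)\big).$$
Since $f$ is continuous at $\sigma_0$, the integral of the right-hand side between $t_n$ and $t_n'$ is $o(s_n)$. Also $P_n^Y(t_n)=o(s_n)$ by (2.4), because $Y\cdot\nu$ vanishes on the rays. Hence $P_n^Y(t_n')=o(s_n)$.

A limit along the radii $e^{t_n'}$ is again a limit at $\sigma_0$, so it is a cone $\mu'$. By the choice of $t_n^*$, its directions lie within $\eta/2$ of the points $\tau_i$. By (2.4),
$$\int\zeta\sum_i\chi_i\,(1-\nu\cdot\tau_i)\,d\mu'=0 .$$
So $\mu'$ is supported on the rays $\ell(\tau_i)$. But its support contains a limit point of $e^{-t_n'}x_n$, and this point lies on none of them. ∎

**Proposition 5.3.** *After passing to a subsequence, the following hold.*

(a) *There is exactly one limit $V_\sigma$ at each $\sigma\in I$. As $\sigma\to\sigma_0$ within $I$, every ray of $V_\sigma$ approaches a ray of $V_{\sigma_0}$. The total weight of the rays approaching $\ell(\tau_i)$ tends to $\theta_i$, and their total degree is eventually $d_i$.*

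(b) *Call $\sigma_0\in I$ regular if no $V_\sigma$ with $\sigma$ near $\sigma_0$ has more rays than $V_{\sigma_0}$. Regular points form a dense open set. Near such a point, the number of rays and their degrees are constant and* (1.3) *holds. In particular,*
$$f'=\sum_id_i^2,\qquad\frac{d}{d\sigma}\Psi(\tau)=\sum_i\frac{|\nabla_i\Psi|^2}{\sigma\theta_i}\ge0 .\tag{5.2}$$

(c) *At a regular point, at least one degree is nonzero.*

*Proof.* We extract a subsequence along which the rescalings by $e^{\sigma s_n}$ converge for all $\sigma$ in a countable dense subset of $I$.

Take any limit at $\sigma_0\in I$, and let $\eta,\delta,\chi_i$ be as in Lemma 5.2 and its proof. Consider the vectors
$$P_{i,n}(s):=\int\zeta\,\chi_i\,S\nu\,dx .$$
By (2.3), their derivatives involve $S$ only on the support of $\nabla\chi_i$. They are therefore uniformly Lipschitz for $|s-\sigma_0s_n|\le\delta s_n/2$. Along a further subsequence, $P_{i,n}(\sigma s_n)/(\pi s_n)$ converges uniformly to a Lipschitz function $p_i(\sigma)$.

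Along this subsequence, the rays of any limit at a nearby $\sigma\in I$ lie in the caps of Lemma 5.2. By (2.4),
$$p_i(\sigma)=\sigma\sum\theta\,\tau,$$
where the sum is over the rays in the $i$-th cap. Their degrees add up to $d_i$, because $u_n$ does not vanish on the part of the cone $\{|\nu-\tau_i|=\eta\}$ between the two scales.

Since $\eta$ is arbitrary, the chosen limit at $\sigma_0$ is determined by the limits on the dense set. So it is unique, and (a) follows.

The number of rays is bounded. In any interval, a point of $I$ at which this number is maximal is regular, so regular points are dense. Near a regular point, each cap contains exactly one ray of $V_\sigma$, with $\sigma\theta_i\tau_i=p_i(\sigma)$. By Lemmas 5.1 and 2.1,
$$P_{i,n}'(\sigma s_n)\to\pi\big(d_i^2\tau_i+\nabla_i\Psi(\tau)\big)\qquad\text{for }\sigma\in I .$$
Dominated convergence gives (1.3). Moreover $f=\sum|p_i|$ on $I$, so the monotone function $f$ is continuous near $\sigma_0$, and all nearby points are regular. The radial and tangential parts of (1.3) give (5.2). This proves (b).

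If all the degrees vanished, $f$ would be constant near $\sigma_0$. By (2.2), there would then be radii $r_n$, with $\log r_n/s_n$ close to $\sigma_0$, for which $\int_{B_3}W_\varepsilon(v_n)\to0$. Estimate (4.2) and Corollary 4.2 would give $E_\varepsilon(v_n,B_1)=o(s_n)$, contrary to (5.1). ∎

Suppose that $u$ is entire and that $F(s)/s$ is bounded above and below by positive constants for large $s$. Then the proposition applies to $u_n=u$ and any $s_n\to\infty$, with $(a,b)=(1/2,2)$. If $F(s)/s\to N\pi$, then $f(\sigma)=N\sigma$, and every blow-down occurs as some $V_1$.

## 6. Rigidity at infinity

### 6.1. Solutions with simple ends

*Proof of Theorem 1.2.* Every $V_\sigma$ has $N$ rays of weight one, so every $\sigma$ is regular. Then (1.3) gives $d_i^2=1$, and $\sum d_i=0$ by Lemma 5.1. The set of blow-downs is compact, so the directions in each of them are separated by some fixed distance $10\eta_0$.

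For each large integer $m$, choose one zero of $u$ on $\partial B_{e^m}$ near each ray. Such zeros exist because the degrees are nonzero. Call their directions $\omega_i(m)$, label them consistently, and interpolate along geodesics. We obtain curves $\omega_i(s)$ with $\omega_i'\to0$ and with constant degrees $d_i$.

Fix a cutoff $\chi$ that equals one on $[0,\eta_0]$ and zero beyond $2\eta_0$. Define
$$\chi_i:=\chi(|\nu-\omega_i(s)|),\qquad P_i(s):=\int\zeta\,\chi_i\,S\nu\,dx,\qquad\tau_i(s):=\frac{P_i(s)}{|P_i(s)|}.$$
By (2.3), (2.4) and (4.3),
$$P_i=\pi s\,(\omega_i+o(1)),\qquad P_i'=\int\zeta\,|x|\,S\nabla\chi_i\,dx+O(|\omega_i'|)=O(1).\tag{6.1}$$

We call $s$ *good* if $F(s+\log s)-F(s-\log s)\le\sqrt s$. Since $F(s)\le Cs$, the remaining values of $s$ in $[t,2t]$ have measure at most $C\sqrt t\log t$. In the first two steps $s$ is large and good, and $v:=u_{e^s}$.

**Step 1. The set $K(v)$ is close to the rays.** Put $\eta:=s^{-1/10}$. Let $x_0\in K(v)$ with $1/3\le|x_0|\le3$. Choose a cutoff $\psi$ on $\mathbb S^2$ that equals one within distance $6\eta$ of $x_0/|x_0|$ and vanishes beyond $7\eta$. Set
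$$T(\rho):=\int_{\partial B_\rho}\psi\,\big(e_\varepsilon-|\partial_\nu v|^2\big).$$
This is the flux of $S$ against $\psi\nu$, so
$$T'(\rho)=\int_{\partial B_\rho}\frac\psi\rho\big(2W_\varepsilon+|\partial_\nu v|^2\big)-\partial_\nu v\cdot(\nabla\psi\cdot\nabla v).$$
Hence the oscillation of $T$ on $[1/4,4]$ is at most $C(\sqrt s+\eta^{-1}s^{3/4})=o(s)$.

Theorem A.2 gives $E_\varepsilon(v,B_\eta(x_0))\ge(2\pi-o(1))\eta s$. Averaging $T$ over $\big|\rho-|x_0|\big|<\eta$, we conclude that $T\ge(\pi-o(1))s$ on all of $[1/4,4]$.

One end carries energy $(\pi+o(1))s$ in $B_2\setminus B_1$, so it cannot contain two such cutoffs with disjoint supports. Therefore the directions of all these points $x_0$ in the $i$-th end lie within $C\eta$ of $\omega_i(s)$, and $|\omega_i'(s)|\le C\eta$.

By (4.3) and a covering argument, the energy in $B_2\setminus B_1$ at distance more than $C\eta$ from the rays $\ell(\omega_i)$ is at most $C\eta^{-3}$. Together with (2.4), this gives
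$$|\tau_i(s)-\omega_i(s)|\le C\eta .\tag{6.2}$$

Now set $L:=s^{1/200}$ and $\lambda:=s^{-1/20}$. The argument above also applies at the neighboring dyadic scales. It shows that $K(v)\cap\{1/(2L)\le|x|\le2L\}$ lies within distance $CL\eta\log s\le\lambda$ of the rays $\ell(\omega_i(s))$.

**Step 2. The current is close to $j_\omega$.** Let $w:=j(v)-j_\omega$. This field is divergence free, and $\int_{B_t}|w|\le Ct^2$ for $t\ge1/L$ by Corollary 4.2. We claim that
$$\Big|\int w\cdot\xi\Big|\le C/L\tag{6.3}$$
uniformly for $\xi$ in a bounded subset of $C_c^\infty(B_3;\mathbb R^3)$.

Write $\xi=\operatorname{curl}A+\nabla\beta$, where $A$ and $\beta$ are $O((1+|x|)^{-2})$ and their gradients are $O((1+|x|)^{-3})$. Then $\int w\cdot\nabla\beta=0$. Multiplying $A$ by a radial cutoff, we obtain a field $A_L$ supported in $\{1/L\le|x|\le L\}$ with
$$|\nabla A_L|\le CL,\qquad\Big|\int w\cdot\operatorname{curl}(A-A_L)\Big|\le C/L .$$

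Near the $i$-th ray write $x=t\omega_i+y$ with $y\perp\omega_i$, and put
$$\beta_i:=\int_0^tA_L(t'\omega_i)\cdot\omega_i\,dt'+A_L(t\omega_i)\cdot y .$$
Then $|A_L-\nabla\beta_i|\le CL|y|$. Let $\psi_i$ be a cutoff that equals one within distance $2\lambda$ of the ray and vanishes beyond $3\lambda$, and define
$$\tilde A:=A_L-\sum_i\psi_i\,(A_L-\nabla\beta_i).$$
The field $\operatorname{curl}(A_L-\tilde A)$ is bounded by $CL$, and its support has measure at most $CL\lambda^2$. By Corollary 4.2,
$$\Big|\int w\cdot\operatorname{curl}(A_L-\tilde A)\Big|\le CL\cdot L^{7/5}(L\lambda^2)^{1/5}\le C/L .$$

The field $\operatorname{curl}\tilde A$ has compact support in the annulus $\{1/(2L)<|x|<2L\}$ with the closed tubes of radius $\lambda$ removed. In this region $q-j_\omega$ is curl free and has no periods, so it is a gradient. Thus $\int(q-j_\omega)\cdot\operatorname{curl}\tilde A=0$. By (4.1), replacing $q$ with $j(v)$ changes this integral by at most $CL^2\varepsilon\sqrt s$. This proves (6.3).

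Near the support of $\zeta\nabla\chi_i$, estimate (4.4) shows that $w$ is locally a harmonic field plus an error $O(\varepsilon^\gamma)$ in $L^2$. Apply (6.3) to radial mollifiers of a fixed small radius. By the mean value property, the $L^2$ norm of $w$ on this support is at most $C/L$. Combining this with (4.4), (6.1), (6.2) and Lemma 2.1, we obtain
$$P_i'=\pi\big(\tau_i+\nabla_i\Psi(\tau)\big)+O(s^{-1/200})\qquad\text{for good }s.\tag{6.4}$$

**Step 3. Convergence.** Let $t:=\log s$ and $\kappa:=1/200$. By (6.1), (6.4) and the bound on the set where $s$ is not good,
$$\frac{d\tau_i}{dt}=a_i(t)\,\nabla_i\Psi(\tau)+R_i(t),\qquad a_i\to1,\qquad\int_t^\infty|R|^2\le Ce^{-\kappa t}.$$
We conclude with the usual Łojasiewicz argument for perturbed gradient flows (see [HT]). Put
$$H(t):=-\Psi(\tau(t))+2\int_t^\infty|R|^2+e^{-\kappa t},\qquad M(t):=|\nabla\Psi(\tau(t))|+|R(t)|+e^{-\kappa t/2}.$$
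For large $t$ we have $M^2\le-CH'$. The curve $\tau$ stays in a compact set of configurations of distinct points, so $H$ decreases to a finite limit $H_\infty$, and $\Psi(\tau(t))\to-H_\infty$.

Since $\Psi$ is real analytic near that compact set, Łojasiewicz's inequality gives $\vartheta\in(0,1/2]$ such that $|\Psi+H_\infty|^{1-\vartheta}\le C|\nabla\Psi|$ along the curve for large $t$. Hence $(H-H_\infty)^{1-\vartheta}\le CM$, and
$$M\le-C\frac{d}{dt}(H-H_\infty)^\vartheta .$$
So $M$ is integrable. It follows that $\tau(t)$ converges, and that its limit is a critical point of $\Psi$. Since $\omega_i-\tau_i\to0$, every blow-down has these directions. ∎

### 6.2. The level $4\pi$

*Proof of Theorem 1.1(1).* We first show that $u$ has four simple ends. Apply Proposition 5.3 along any sequence $s_n\to\infty$, so that $f(\sigma)=4\sigma$.

Each $V_\sigma$ has at most four rays. At a regular point, $\sum d_i^2=4$ and $\sum d_i=0$. So there are exactly four rays, with weight one and degrees $1,1,-1,-1$. Conversely, every point with four rays is regular.

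Suppose that $\sigma_1$ is not regular. By (a) and the density of regular points, the weights of $V_{\sigma_1}$ are integers. There are at most three of them, they add up to four, and $\sum\theta_i\tau_i=0$. Hence $V_{\sigma_1}$ is a line of weight two. Its two rays have degrees $\pm d$, with $d\in\{0,2\}$. By (a), every non-regular point near $\sigma_1$ has the same value of $d$.

If $d=0$, start from a regular point slightly below $\sigma_1$ and increase $\sigma$ up to the first non-regular point. Rays of opposite degree collide there, so $\Psi\to-\infty$. If $d=2$, start slightly above $\sigma_1$ and decrease $\sigma$. Then rays of equal degree collide, so $\Psi\to+\infty$. Both cases contradict (5.2). Thus every blow-down has four rays of weight one.

By Theorem 1.2 the blow-down is unique and is critical for $\Psi$. Label its directions so that $d_1=d_2=1$. Since $\sum\tau_i=0$, the vectors $\tau_1+\tau_k$, $k=2,3,4$, are pairwise orthogonal. In a suitable orthonormal frame the four directions are therefore
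$$(\alpha,\beta,\gamma),\quad(\alpha,-\beta,-\gamma),\quad(-\alpha,\beta,-\gamma),\quad(-\alpha,-\beta,\gamma).$$
On configurations of this form,
$$\Psi=2\log\frac{(1-\beta^2)(1-\gamma^2)}{1-\alpha^2}+\text{const}.$$
Criticality under the constraint $\alpha^2+\beta^2+\gamma^2=1$ gives a multiplier $\lambda$ with
$$\frac{\alpha}{1-\alpha^2}=\lambda\alpha,\qquad-\frac{\beta}{1-\beta^2}=\lambda\beta,\qquad-\frac{\gamma}{1-\gamma^2}=\lambda\gamma .$$
The directions are distinct, so at least two of $\alpha,\beta,\gamma$ are nonzero. Hence $\lambda<0$, then $\alpha=0$, and finally $\beta^2=\gamma^2=1/2$. The four rays form two perpendicular lines. ∎

## 7. The entire solutions

We now prove Theorem 1.3. Recall that $N=|G|$. If the maps $u_n$ are symmetric, every $V_\sigma$ is $G$-invariant, and $g\in G$ multiplies the degree of a ray by $\det g$. In particular, a ray contained in a mirror has degree zero. Proposition 5.3(c) then gives the following fact.

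$(*)$ *At a regular point, $V_\sigma$ contains an orbit of $N$ distinct rays lying outside the mirrors.*

### 7.1. Upper bound

**Proposition 7.1.** *For every $\delta\in(0,1)$ there is $r_\delta$, independent of $R$ and $c$, such that the solutions of Proposition 3.2 satisfy*
$$E(u,B_r)\le(N+\delta)\,\pi r\log r\qquad\text{for }r_\delta\le r\le R .$$

*Proof.* Suppose that solutions $u_n$ in $B_{R_n}$ violate the bound at radii tending to infinity. Let $s_n\to\infty$ be the largest number below $\log R_n$ with $F_n(s_n)=(N+\delta)\pi s_n$.

By monotonicity, $F_n(s_n)\le N\pi\log R_n+C$. Hence $\log R_n\ge bs_n$ for large $n$, where $b:=(N+\delta)/(N+\delta/2)$. So Section 5 applies on $(1,b)$, and there
$$N+\delta\le f(\sigma)\le(N+\delta)\sigma .$$
The total weight $f(\sigma)/\sigma$ therefore lies strictly between $N$ and $N+1$.

At a regular point, the $N$ rays in $(*)$ have a common weight smaller than two. By Lemma 5.1 this weight is one. The remaining rays then have total weight strictly between zero and one, which is impossible. ∎

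Fix $c$ and let $R\to\infty$. By elliptic estimates, a subsequence converges in $C^2_{\rm loc}$ to a symmetric entire solution $u=u^c$ with
$$u(0)=c,\qquad\limsup_{s\to\infty}F(s)/s\le N\pi .$$

### 7.2. Lower bound and blow-down

The set $K(u)$ is nonempty. Otherwise $u=\rho e^{i\varphi}$ globally, with $\rho\ge1/2$ and $\operatorname{div}(\rho^2\nabla\varphi)=0$. Corollary 4.2 and local boundedness would make $\varphi$ bounded, hence constant by the De Giorgi–Moser Liouville theorem. The maximum principle would then give $\rho\equiv1$, contrary to $u(0)=c$.

Thus $\liminf F(s)/s>0$ by Theorem A.2, and Proposition 5.3 applies along any $s_n\to\infty$. By $(*)$ and the upper bound, $f(\sigma)=N\sigma$ at every regular point. Since $f$ is monotone, this holds everywhere. Hence $F(s)/s\to N\pi$.

At a regular point, $V_\sigma$ is the orbit of one ray $\ell(\tau)$, with $\tau\in\Delta$, weight one and degree $\pm1$. On such configurations $\Psi=N\Gamma(\tau)$, where
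$$\Gamma(\tau):=-\sum_{g\ne\mathrm{id}}\det g\,\log|\tau-g\tau| .$$

The next lemma is a known property of convex domains (see [KM]). We include the short proof.

**Lemma 7.2.** *The function $\Gamma$ is the logarithm of the conformal radius of $\Delta$. It tends to $-\infty$ at $\partial\Delta$ and has exactly one critical point $\tau_G$.*

*Proof.* By reflection, $-\sum_g\det g\log|\omega-g\tau|$ is the Green function of $\Delta$, and $\Gamma$ is its regular part on the diagonal. Comparison with the hemispheres containing $\Delta$ gives the boundary behavior.

Let $\tau$ be a critical point, and use a stereographic coordinate centered at $\tau$. In this coordinate $\Delta$ is an intersection of disks, hence convex. Let $\phi(z)=a_1(z+a_2z^2+a_3z^3+\cdots)$ be its Riemann map. Then
$$\Gamma(\phi(z))=\log\frac{2(1-|z|^2)|\phi'(z)|}{1+|\phi(z)|^2}.$$
Criticality gives $a_2=0$. Convexity gives $\operatorname{Re}(1+z\phi''/\phi')>0$, so $|6a_3|\le2$ by Carathéodory's coefficient bound. The quadratic part of $\Gamma\circ\phi$ is
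$$-(1+|a_1|^2)|z|^2+3\operatorname{Re}(a_3z^2),$$
which is negative definite.

So every critical point is a nondegenerate maximum. Their basins under the gradient flow are disjoint open sets that cover the connected set $\Delta$. Hence there is only one. ∎

Start from a regular point and increase $\sigma$. By (5.2) and Lemma 7.2, $\tau(\sigma)$ stays in a compact subset of $\Delta$. By Proposition 5.3(a), the $N$ rays therefore remain distinct, and all later points are regular. Since regular points are dense, $\sigma=1$ is regular.

Thus $u$ has $N$ simple ends, and the directions of each blow-down lie outside the mirrors. By Theorem 1.2 and Lemma 7.2, the blow-down is unique and is the orbit of $\ell(\tau_G)$.

### 7.3. Further properties of the entire solutions

We show first that different values of $c$ give non-congruent solutions. Let $H$ be the group of isometries that preserve $|u^c|$. Their linear parts preserve the blow-down, which is a finite union of at least four rays. So the linear parts form a finite group. Moreover, $H$ contains no nontrivial translation, since otherwise the support of the blow-down would be invariant along a line.

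Hence $H$ is finite and has a fixed point. By Definition 3.1, this point can only be the origin. A congruence between $u^c$ and $u^{c'}$ must therefore fix the origin, which gives $c=c'$.

For instability we adapt the classical argument for Neumann problems in convex domains (see [JM]). The second variation is
$$\mathcal Q(v):=\int|\nabla v|^2-(1-|u|^2)|v|^2+2(u\cdot v)^2 .$$

**Lemma 7.3.** *Let $u$ be an entire solution with $E(u,B_r)=o(r^2)$ that is even across a plane $\{x\cdot n=0\}$. If $\partial_nu\not\equiv0$, then $u$ is unstable.*

*Proof.* The function $\partial_nu$ solves the linearized equation and vanishes on the plane. So $v:=\mathbf 1_{\{x\cdot n>0\}}\partial_nu$ is locally Lipschitz. For standard cutoffs $\xi_r$ at scale $r$,
$$\mathcal Q(\xi_rv)=\int|\nabla\xi_r|^2|v|^2\to0 .$$
If $\mathcal Q\ge0$, the Cauchy–Schwarz inequality for $\mathcal Q$ shows that $v$ solves the linearized equation weakly in $\mathbb R^3$. Since $v$ vanishes on a half-space, unique continuation gives $v\equiv0$, and hence $\partial_nu\equiv0$. ∎

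The solutions $u^c$ are not invariant under any translation, so the lemma applies to each mirror. This completes the proof of Theorem 1.3, and hence of Theorem 1.1(2).

## 8. The saddle solution

*Proof of Theorem 1.4.* Let $u$ satisfy the assumptions.

**Step 1. Asymptotics.** With $z:=(x_1+ix_2)/(|x|+x_3)$, let $u_*$ be the unit complex number in the direction of $i(1-z^2)/(1+z^2)$. This map is smooth outside $X$ and satisfies (1.2). Its current $j_*$ is the field $j_\tau$ of the cross with alternating degrees. In particular $\operatorname{div}j_*=0$ and $|j_*|\le C/\operatorname{dist}(\cdot,X)$.

Note that $u=0$ on $X$. Where $u\ne0$, conditions (1.2) allow us to write $u=\rho e^{i\varphi}u_*$ with $|\varphi|\le\pi/2$, and $\varphi$ is odd in each variable. Let $\gamma$ be a smooth function that vanishes on $[0,1/4]$ and equals one on $[1/2,1]$, and put $\psi:=\gamma(\rho)\varphi$. Then
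$$\nabla\psi=j(u)-j_*+k,\qquad|k|\le C(1-\rho^2)|\nabla u|+C|j_*|\mathbf 1_{\{\rho<1/2\}} .$$
Theorem A.1 gives $\int_{B_r}(1-\rho^2)^2\le Cr$. Hence $\int_{B_r}|k|\le Cr\sqrt{\log r}$ for large $r$.

Now $\Delta\psi=\operatorname{div}k$. The Newtonian potential of $\operatorname{div}k$ is bounded by $C|x|^{-2}*|k|$, so its $L^1(B_r)$ norm is at most $Cr^2\sqrt{\log r}$. It differs from the bounded function $\psi$ by a harmonic function with bounded $L^1$ means, that is, by a constant. This constant is zero because $\psi$ is odd. Since $|u-u_*|^2\le C(1-\rho)^2+C|\psi|$, we conclude that
$$\int_{B_r}|u-u_*|^2\le Cr^2\sqrt{\log r}.\tag{8.1}$$

**Step 2. Uniqueness.** Let $v$ be a second such solution. We use the test functions of Brezis and Oswald [BO]. For $m\in\{1,2\}$ and $\delta>0$, put $\alpha:=u_m+\delta$ and $\beta:=v_m+\delta$ in $Q$, and let $\xi$ be a cutoff.

Test the equation for $u_m$ with $\xi^2(\alpha^2-\beta^2)/\alpha$, test the equation for $v_m$ with $\xi^2(\alpha^2-\beta^2)/\beta$, and subtract. There are no boundary terms, because on each face of $Q$ either the test functions or the normal derivatives vanish. The gradient terms add up to
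$$\int_Q\xi^2(\alpha^2+\beta^2)\Big|\nabla\log\frac\alpha\beta\Big|^2+2\xi(\alpha^2-\beta^2)\,\nabla\xi\cdot\nabla\log\frac\alpha\beta .$$
We apply Young's inequality, let $\delta\to0$ and sum over $m$. The result is
$$\int_Q\xi^2\Big[(|u|^2-|v|^2)^2+\frac12\sum_m(u_m^2+v_m^2)\Big|\nabla\log\frac{u_m}{v_m}\Big|^2\Big]\le4\int_Q|\nabla\xi|^2|u-v|^2 .$$

Take for $\xi$ the logarithmic cutoff between the radii $r$ and $r^2$. By (8.1), the right-hand side is at most $C/\sqrt{\log r}$. So each ratio $u_m/v_m$ is constant, and (8.1) shows that both constants equal one.

**Step 3. Instability.** The map $u(x_2,x_1,x_3)$ satisfies the same assumptions, so it equals $u$. Thus $u$ is even across $\{x_1=x_2\}$. It is not invariant in the normal direction, because it vanishes on $X$ and not on all of $\{x_3=0\}$ [CP]. Lemma 7.3 shows that it is unstable. ∎

## Appendix

We state, in dimension three, the results on (GL$_\varepsilon$) used above. All solutions satisfy $|v|\le1$.

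**Theorem A.1** (Potential bound; [BOS], [PS, Proposition A.5]). *If $v$ solves* (GL$_\varepsilon$) *in $B_4$, with $E_\varepsilon(v,B_4)\le\Lambda|\log\varepsilon|$ and $\varepsilon\le\varepsilon_0(\Lambda)$, then $\int_{B_3}W_\varepsilon\le C(\Lambda)$.*

**Theorem A.2** (Clearing-out; [PS, Corollary 1.7]). *For every $\kappa>0$ there is $c_\kappa>0$ with the following property. If $v$ solves* (GL$_\varepsilon$) *in $B_\eta(x)$, with $\varepsilon\le c_\kappa\eta$ and $x\in K(v)$, then*
$$E_\varepsilon(v,B_\eta(x))\ge(2\pi-\kappa)\,\eta\log(\eta/\varepsilon).$$

**Theorem A.3** ([BBO, BOS, PS]). *Let $v_n$ solve* (GL$_{\varepsilon_n}$) *in a ball, with $\varepsilon_n\to0$ and energy $O(|\log\varepsilon_n|)$. Along a subsequence,*
$$\frac{e_{\varepsilon_n}(v_n)}{\pi|\log\varepsilon_n|}\,dx\rightharpoonup|V|+g\,dx,$$
*where $g\ge0$ is smooth and $V$ is a stationary rectifiable $1$-varifold. The sets $K(v_n)$ converge to the support of $V$ in the local Hausdorff sense. The density of $V$ is at least one on its support, and it belongs to $\{1\}\cup[2,\infty)$ at $|V|$-almost every point.*
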